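\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{sublemma}[lemma]{Sublemma}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\def\ve{\varepsilon}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\vol{\mathop{\rm vol}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}

\begin{document}
\title{Uniquely Ergodic Volume-Preserving Diffeomorphisms\\ with Positive Metric Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{center}
\begin{minipage}{130mm}
{\bf Abstract}: A volume-preserving diffeomorphism is uniquely ergodic if all its orbits are equidistributed with respect to the volume. We show that this is compatible with positive metric entropy: for $d\ge 8$, there are $C^\infty$ diffeomorphisms of $\T^d$, arbitrarily close to any translation, whose only invariant probability measure is the Lebesgue measure and which have a positive Lyapunov exponent almost everywhere. This answers Herman's question on strict ergodicity and entropy within the class of conservative systems. As applications, we show that Katok's intermediate entropy conjecture fails in this class, and that positive metric entropy does not yield a closing lemma, even if periodic pseudo orbits are only to be traced on average.
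\end{minipage}
\end{center}

\section{Introduction}

The purpose of this paper is to decide whether the hyperbolicity seen by the volume forces a conservative system to have more than one kind of orbit, when a center direction is allowed. For an Anosov diffeomorphism, the shadowing property produces periodic orbits, horseshoes and ergodic measures of all entropies up to the topological entropy. Katok \cite{Katok} obtained the closing lemma and horseshoes for any measure of positive entropy without zero Lyapunov exponents. In the presence of a center direction, Hu, Zhou and Zhu \cite{HZZ} proved that partially hyperbolic diffeomorphisms have the \emph{quasi-shadowing property}: pseudo orbits can be traced provided that small motions along the center are permitted. When the center foliation is $C^1$, they deduced a closing lemma for center leaves. To get true orbits and new invariant measures from such results, one has to dispose of the center motions.

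Two problems ask how far this can be done. Herman asked whether positive entropy is compatible, for diffeomorphisms, with minimality or with \emph{strict ergodicity}, that is, minimality together with unique ergodicity (see \cite[p.~141]{Katok} and \cite{BCL}). Katok conjectured that a $C^2$ diffeomorphism $f$ has ergodic measures of every entropy in $[0,h_{\rm top}(f))$.

On surfaces both problems are settled by \cite{Katok}. Herman \cite{Herman} constructed a minimal analytic diffeomorphism of a $4$-manifold which preserves a volume of positive entropy, but it is not uniquely ergodic. Indeed, Sun \cite{Sun} showed that skew products with nonzero exponents along the fibers have further invariant measures. Rees \cite{Rees} found a minimal homeomorphism of $\T^2$ with positive entropy, and B\'eguin, Crovisier and Le Roux \cite{BCL} found strictly ergodic ones. Recently, Lin and Tian \cite{LT} realized prescribed entropy functions by smooth diffeomorphisms in dimension at least three, so Katok's conjecture does not hold without further hypotheses. In their examples the entropy is carried by a minimal Cantor set.

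In this paper we treat the conservative case, which is the setting of Herman's example. We show in Theorem A that there are $C^\infty$ diffeomorphisms with positive entropy whose only invariant probability measure is \emph{the volume itself}. Theorem B is the corresponding result for flows, and Theorem C gives the consequences for closing and shadowing.

The requirement that the measure be smooth changes the nature of the problem. A singular measure can be placed on a strictly ergodic subshift of a horseshoe, where the unwanted itineraries are absent from the start. The volume, in contrast, fills whole unstable disks, so that every choice of a future itinerary is made by some point. An orbit that makes atypical choices must therefore be detected and corrected by the dynamics.

We do this by the approximation by conjugation method of Anosov and Katok \cite{AK}, in the Baire category form of Fathi and Herman \cite{FH}, with models of positive metric entropy. Each model has a circle valued first integral $\sigma$. We make $\sigma$ drift, at a speed which is much larger for atypical orbits than for typical ones. Atypical orbits are then hurried into a sector of the circle in which all orbits equidistribute, and they spend most of their time there. In general such a drift destroys the first integral, so that each step would use up one dimension. The main point is to take as speed a \emph{winding number} around invariant solid tori. The drift then only replaces the level sets of $\sigma$ by finite covers, and a new first integral appears. Theorem D provides a flow with enough winding numbers to detect every atypical behavior. Among the other ingredients, the cancellation of a motion by its mirror image goes back to Wilson \cite{Wilson}, and the spreading of orbits by loops of diffeomorphisms to \cite{FH} and Glasner and Weiss \cite{GW}.

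The results are stated in Section 2. In Section 3 we prove Theorem D. Section 4 introduces the models and the operations on them. The proofs of Theorems A and B are given in Section 5, and that of Theorem C in Section 6.

\section{Definitions and statement of results}

Let $\T=\R/\Z$. Smooth means $C^\infty$, and maps and vector fields are approximated in the $C^\infty$ topology. We denote by $\vol$ the Lebesgue measure, by $|I|$ the measure of $I\subset\T$, and by $W^t$ the flow of a vector field $W$. We also write $\nu(\varphi)=\int\varphi\,d\nu$.

\begin{ThmA}
Let $d\ge8$. Every $C^\infty$ neighborhood of a translation of $\T^d$ contains a diffeomorphism $f$ such that $\vol$ is the only $f$-invariant probability measure and $h_{\vol}(f)>0$.
\end{ThmA}

Such an $f$ is minimal, since its invariant measure has full support.

\begin{ThmB}
Every $C^\infty$ neighborhood of a constant vector field on $\T^9$ contains a vector field $W$ such that $\vol$ is the only invariant probability measure of its flow and $h_{\vol}(W^1)>0$.
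\end{ThmB}

A minimal map has periodic $\delta$-pseudo orbits through every point, for every $\delta>0$. For our examples none of them can be traced.

\begin{ThmC}
Let $f$ be as in Theorem A.
\begin{enumerate}
\item[(a)] No invariant probability measure of $f$ has entropy in the nonempty interval $[0,h_{\rm top}(f))$.
\item[(b)] The stable, center and unstable Oseledets subspaces are all nontrivial almost everywhere.
\item[(c)] There is $\ve>0$ such that for any periodic sequence $\{x_k\}_{k\in\Z}$ and any point $x$,
$$\liminf_{n\to\infty}\frac1n\sum_{k=0}^{n-1}d(f^k(x),x_k)\ge\ve .$$
\end{enumerate}
\end{ThmC}

Now we describe the building block. Let $\Sigma=\R^2\times\T$, with the involution $R(x_1,x_2,t)=(x_2,x_1,-t)$. On any space with an involution $R$, we call a vector field $W$ \emph{reversible} if $R_*W=-W$, a function $\varphi$ \emph{even} if $\varphi\circ R=\varphi$, and \emph{odd} if $\varphi\circ R=-\varphi$. For a smooth $\T$-valued function $h$, the derivative $Wh$ is a real function.

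\begin{ThmD}
There are a smooth, compactly supported, divergence free, reversible vector field $Z$ on $\Sigma$ and a compact connected set $\Lambda$ of positive volume, invariant under $Z^t$ and $R$, with the following properties.
\begin{enumerate}
\item[(a)] The normalized volume $\mu$ on $\Lambda$ is ergodic and has positive entropy. The set $\Lambda_0$ of zeros of $Z$ in $\Lambda$ has measure zero.
\item[(b)] Every neighborhood of $\Lambda$ contains the support of a \emph{cutoff}, that is, a smooth even compactly supported function $\chi:\Sigma\to[0,1]$ with $Z\chi=0$ and $\chi=1$ near $\Lambda$.
\item[(c)] Every continuous function on $\Lambda$ vanishing on $\Lambda_0$ is a uniform limit of functions $\frac1k Zh$, where $k\in\mathbb N$ and $h$ is a smooth $\T$-valued function defined near $\Lambda$.
\end{enumerate}
\end{ThmD}

\begin{remark}
By \cite{Katok}, Theorem A is false for $d=2$. We do not know whether it holds for $3\le d\le7$.
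\end{remark}

We use freely that if $W_n\to W$, then limits of $W_n$-invariant measures are $W$-invariant. We also need three standard facts. Entropy is extended to finite measures by homogeneity.

\begin{enumerate}
\item[(F1)] (Furstenberg \cite{Furst}) Suppose a continuous flow or map on a compact space $E\times\T^k$ commutes with the translations of $\T^k$. If $\lambda\times\vol$ is an ergodic invariant probability measure, then it is the only invariant measure projecting to $\lambda$.
\item[(F2)] (Abramov \cite{Abramov}) For a smooth $J>0$, the map $\nu\mapsto J\nu$ is a bijection from the compactly supported invariant measures of $W$ to those of $W/J$. It preserves ergodicity and entropy.
\item[(F3)] (The disk theorem and Moser's theorem \cite{Moser}; see \cite{AK}) Let $O\subset\R^k\times\T^l$, $k+l\ge2$, be open and connected. Orientation preserving isometries from finitely many disjoint closed cubes in $O$ onto disjoint closed cubes in $O$ extend to the end point of a compactly supported volume-preserving isotopy of $O$ starting at the identity.
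\end{enumerate}

\section{A flow with many winding numbers}

We prove Theorem D in this section. The flow realizes the baker map, modified so that countably many tubes of orbits close up.

\subsection{The return map}

Write $(u,v)\in S=[0,1]^2$ in base two as $u=0.\omega_0\omega_1\ldots$, $v=0.\omega_{-1}\omega_{-2}\ldots$. The shift is the baker map $A$, equal to $(2u,v/2)$ on the left half of $S$ and to $(2u-1,(v+1)/2)$ on the right half. Call a point \emph{regular} if neither coordinate is dyadic.

Let $w_1,w_2,\ldots$ list the binary words that begin and end with $1$ and are not palindromes, each one infinitely often. Put $W_i=0^{j_i}w_i0^{j_i}$ and let $n_i$ be its length. The integers $j_i$ will be chosen inductively, with $j_{i+1}>n_i$. Let $W_{-i}$ be $W_i$ read backwards, $n_{-i}=n_i$ and $j_{-i}=j_i$. For $i\ne0$, let $C_i$ be the closed rectangle of points whose digits in the places $-2n_i,\ldots,3n_i-1$ form the word $0^{2n_i}W_i0^{2n_i}$. Let $D_i=A^{n_i}C_i$. Thus
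$$C_i=[0.W_i,\,0.W_i+2^{-3n_i}]\times[0,2^{-2n_i}],$$
$D_i$ is the reflection of $C_{-i}$ in the diagonal, and both lie in the corner $S_i=[0,2^{-j_i}]^2$. Let $s_i$ exchange $C_i$ and $D_i$ by $A^{\pm n_i}$ and fix the other points. Put
$$\mathcal T=\bigcup_{i\ne0}\ \bigcup_{0\le r<n_i}A^rC_i .$$
The area of $\mathcal T$ is at most $\sum_{i\ne0} n_i2^{-5n_i}<1$.

For a regular point $p$, call $[a,a+n_i]$ an \emph{occurrence} of level $|i|$ if $A^ap\in C_i$. Suppose two occurrences meet, of types $i$ and $i'$ with $|i'|\le|i|$. Because of the margins of zeros, the ones of $W_{i'}$ are among those of $W_i$. If $|i'|<|i|$, then the smaller occurrence lies in the interior of the larger one, since $n_{i'}<j_i$. If $|i'|=|i|$, then the occurrences coincide and $i'=i$, since $w_{|i|}$ is not a palindrome. The margins also show that an occurrence lying to the right of $[a,a+n_i]$ begins at $a+2n_i$ or later.

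Hence the $s_i$ have disjoint supports on regular points. Let $s$ be their product and $P=s\circ A$. The map $P$ jumps over an occurrence when it reaches its left end, and goes back to the left end when it reaches the right end. So a regular point of $A^rC_i$, $0\le r<n_i$, is fixed by an iterate $P^k$, $k\le n_i$, which is the identity near it. Outside $\mathcal T$, the map $P=A^\tau$ is the first return map of $A$ to $S\setminus\mathcal T$. Here $\tau(p)=1+n_i$ if $Ap\in C_i$, and $\tau(p)=1$ otherwise. A jump of length $n_i$ is followed by at least $n_i-1$ ordinary steps. By the ergodic theorem,
\begin{equation}\label{tau}
\int\tau\,d\nu<\infty\quad\text{for each finite $P$-invariant measure $\nu$ on the regular points of }S\setminus\mathcal T.
\end{equation}

\subsection{The vector field}

Fix a smooth $F_0:\R\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $F_0'>0$ on $(0,1)$. Let $Z_0=F_0'(x_1)F_0'(x_2)\partial_t$. We give its orbits the \emph{labels} $\ell(x_1,x_2)=(F_0(x_1),F_0(x_2))\in S$, so that the flux is the area of labels.

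Divide $[0,1]$ into intervals of lengths $a_k,\ldots,a_0$ from left to right, with $k\le3$. On an interval of values of $t$, let $b(t)$ increase strictly from $0$ to $1$ and be flat at the ends. Put
$$F(x_1,t)=a_0F_0(x_1)+\sum_{r=1}^ka_r\Big[(1-b)^2F_0(x_1)+2b(1-b)F_0\Big(\frac{x_1+9}{10}\Big)+b^2F_0(x_1+3r)\Big].$$
Define $G(x_2,t)$ in the same way from a second division. The two divisions form a \emph{grid} in $S$. The field $\nabla F\times\nabla G$ is divergence free, preserves the label $(F,G)$, and has a positive $t$-component wherever it is not zero. We call it a \emph{splitting}. It begins as $Z_0$ and ends as a sum of translates of $Z_0$ on disjoint unit squares, one for each rectangle of the grid, weighted by the area of that rectangle. Orbits with labels on the grid lines tend to zeros of the field, and the other orbits cross. The opposite process is a \emph{merging}. While the squares are apart, a square of weight $a$ can be moved along a path $\gamma(t)$ by the divergence free field $aF_0'(x_1-\gamma_1)F_0'(x_2-\gamma_2)(\partial_t+\gamma')$.

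We define $Z$ for $0<t\le1/2$, put $Z=Z_0$ at $t=0$, and extend by $R_*Z=-Z$.

For $t\in[1/4,1/2]$, split $S$ into its left and right halves, move the first square from $[-3,-2]\times[0,1]$ to $[-3,-2]^2$, and stop. The field is then symmetric in $x_1,x_2$. With its mirror image it forms a \emph{block} over $[1/4,3/4]$ which acts on labels by $A$.

For $t\in[2^{-i-2},2^{-i-1}]$, $i\ge1$, split along the $4\times4$ grid spanned by the sides of $C_i$ and $D_i$. Exchange the two corresponding squares along fixed paths in $\{x_1,x_2<0\}$, avoiding each other and the remaining squares. Then merge. This block acts by $s_i$, and its mirror image acts by $s_{-i}$. In both divisions $a_1+a_2+a_3\le2^{-j_i}$. So we can choose $j_i$ so large that $\|Z-Z_0\|_{C^i}\le2^{-i}$ on the block. Then $Z$ is smooth, and its return map to $\{t=1/4\}$ is $P$.

\begin{proof}[Proof of Theorem D]
Let $\Omega$ be the union of the nonconstant closed orbits whose Poincar\'e map is locally the identity. It is open. Let $\Lambda'=\supp Z\setminus\Omega$.

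Consider an orbit in $\Lambda'$ crossing $\{t=1/4\}$ infinitely often in both directions. The grid lines accumulate only on $\partial S$, so the iterates of $P$ are affine near its labels. If one of the labels were in $\mathcal T$, then some iterate would be locally the identity, and the orbit would lie in $\Omega$. So $P=A^\tau$ along the orbit. The labels are regular, since a dyadic coordinate would reach $\partial S$ in the future or in the past.

The zeros of $Z$ in $\supp Z$ lie in countably many surfaces. Hence, modulo a null set, the flow on $\Lambda'$ is a special flow with integrable roof over the map induced by $A$ on $S\setminus\mathcal T$. So it is ergodic and has positive entropy. This is (a) for $\Lambda'$.

A point outside $\Lambda'$ lies in $\Omega$ or outside $\supp Z$. In both cases some smooth nonnegative first integral is positive at this point and vanishes near $\Lambda'$. Given a bounded open neighborhood of $\Lambda'$, a finite sum of such functions is even and larger than $1$ outside this neighborhood. Composing with a step function gives (b) for $\Lambda'$.

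Property (c) for $\Lambda'$ follows from Lemma \ref{Lwind} below and the Hahn--Banach theorem, since the functions $\frac1kZh$ form a vector space over $\mathbb Q$.

Finally, let $\Lambda$ be the component of $\Lambda'$ containing the connected set $\supp\mu$. It inherits (a). It inherits (b) because it is an intersection of open and closed subsets of $\Lambda'$, and (c) by Tietze's theorem.
\end{proof}

\begin{lemma}\label{Lwind}
Let $\nu$ be a finite signed measure on $\Lambda'$ with $\nu(Zh)=0$ for every smooth $\T$-valued $h$ defined near $\Lambda'$. Then $\nu$ is concentrated on the zeros of $Z$.
\end{lemma}

\begin{proof}
Real valued functions $h$ show that $\nu$ is invariant. The part of $\nu$ on $\{Z\ne0\}$ is determined by its flux $\nu_0$ through $\{t=1/4\}$. This is a finite signed $P$-invariant measure on the regular points of $S\setminus\mathcal T$. For a continuous $h:\Lambda'\to\T$, let $\Delta h(p)\in\R$ be the increment of $h$ along the orbit from $p$ to $Pp$. Then
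\begin{equation}\label{incr}
\int\Delta h\,d\nu_0=0,
\end{equation}
because $h$ differs from a smooth function by a continuous real function. By \eqref{tau}, the formula $\hat\nu(\varphi)=\int\sum_{l<\tau}\varphi\circ A^l\,d\nu_0$ defines a finite signed $A$-invariant measure on the regular points. It suffices to prove that $\hat\nu=0$.

Fix a word $w$ of our list and an index $i$ with $w_i=w$, and write $n=n_i$. Take a short horizontal segment $e_0$ through a regular point of $C_i$. Call $e_r=A^re_0=I_r\times\{v_r\}$, $0\le r\le n$, the \emph{slits}. The orbits with labels in $e_0,\ldots,e_{n-1}$ at $t=1/4$ lie in $\Omega$. Their labels fill $e_1,\ldots,e_n$ from the end of the block of $A$ until the block of $s_i$, and $e_0,\ldots,e_{n-1}$ afterwards.

Let $\vartheta_r:[0,1]\to[0,1]$ be continuous, equal to $0$ on the left of $I_r$ and to $1$ on its right. Put $g_r(u,v)=\vartheta_r(u)1_{\{v<v_r\}}$ mod $1$. This function is continuous off $e_r$, and vanishes except directly below $e_r$. On a closed rectangle disjoint from $e_r$ it has a continuous real lift bounded by $1$. Let $g^-=\sum_{r=0}^{n-1}g_r$ and $g^+=\sum_{r=1}^ng_r$. Off the slits we have
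\begin{equation}\label{cocycle}
g^+\circ A-g^-=\phi_i \pmod 1,\qquad \phi_i(u,v)=1_{\{u<1/2\}}\sum_r\vartheta_{r+1}(2u),
\end{equation}
where the sum is over those $r<n$ for which $e_r$ is in the right half of $S$. These $r$ correspond to the ones of $w$. So $0\le\phi_i\le|w|$, where $|w|$ is the length of $w$.

We construct $h$ block by block. Suppose $\T$-valued functions of the label are prescribed before and after a block, and that their difference along orbits has a continuous real lift on each closed rectangle of the grid, off the slits. We let $h$ be the first function during the splitting, add the lift gradually while the squares are apart, and let $h$ be the second function during the merging. Then $h$ is continuous on the part of $\Lambda'$ in the block, and its increment is the lift. We prescribe $g^+$ from $t=-1/4$ until the block of $s_i$, and $g^-$ from there until $t=1/4$. The lifts are chosen as follows.

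\begin{enumerate}
\item[(1)] For the block of $A$, take $\phi_i$.
\item[(2)] For $s_k$ with $|k|<i$, take $\sum_{l<n_k}\phi_i\circ A^l$ on $C_k$, the opposite of the corresponding value on $D_k$, and $0$ elsewhere. This is a lift by \eqref{cocycle}. Indeed, $g^+=g^-$ outside $S_i$, and the rectangles $A^lC_k$, $0\le l\le n_k$, do not meet $S_i$.
\item[(3)] For $s_k$ with $|k|\ge i$ and $k\ne i$, there are no slits in $C_k\cup D_k$. Take lifts bounded by $2n$ there, and $0$ elsewhere.
\item[(4)] For $s_i$ we have to lift $g^-\circ s_i-g^+$. On $D_i$ the terms $g_0\circ s_i$ and $g_n$ cancel. All remaining terms on $C_i$ and $D_i$ have lifts bounded by $1$. On the other rectangles the function is $g_0-g_n$. Take a lift bounded by $2$, and equal to $0$ on the rectangles not contained in $S_i$.
\end{enumerate}

We use this rule only for finitely many blocks. The remaining ones fill a thin slab $\{|t|\le t_*\}$, in which we put $h=g^+\circ\ell$. For small $t_*$ this is continuous on $\Lambda'$, because $\ell^{-1}(e_r)\times\{0\}\subset\Omega$ for $1\le r\le n$. Along an orbit crossing the slab, the oscillation of $\ell$ tends to $0$ uniformly as $t_*\to0$. So we may assume that the increment across the slab is at most $1/i$.

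Adding the increments, we get $\Delta h=\sum_{l<\tau}\phi_i\circ A^l+E_i$ on the regular points of $S\setminus\mathcal T$, where
$$|E_i(p)|\le 1/i+(|w|+4)\,\tau(p)\,1_{\{Ap\in S_i\text{ or }Pp\in S_i\}}.$$
Let $i\to\infty$ with $w_i=w$. By \eqref{tau}, \eqref{incr} and dominated convergence,
$$L(w):=\sum_{w=w'1w''}\hat\nu\{0.0w''<u<1/2\}=0,$$
where the sum is over the ones of $w$.

Let $w$ be a word ending with $1$, and let $w^\circ$ be $w$ without its leading zeros. If neither $1w$ nor $w^\circ$ is a palindrome, then
$$\hat\nu\{0.0w<u<1/2\}=L(1w)-L(w^\circ)=0 .$$
This applies to $w=w'0^r1$ whenever $w'$ contains at least two ones and $r$ is large. The corresponding numbers $0.0w$ are dense in $(0,1/2)$. So $\hat\nu$ vanishes on the cylinders beginning with $0$, and by invariance on all cylinders containing a $0$. The measure of the cylinder $1^r$ is then independent of $r$, and it tends to $0$. Hence $\hat\nu=0$.
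\end{proof}

\section{Models and their perturbations}

\subsection{The models}

Let $N=\T^5$, $B=(-1/2,1/2)^5\subset N$, and let $R={\rm diag}(1,-1,-1,-1,-1)$ act on $N$. We write the points of $M=\T^9=\T^3\times\T\times N$ as $(\xi,z,p)$. On $\Sigma\times\T^2$ we put $R(x,\theta,\sigma)=(Rx,-\theta,-\sigma)$, and we abbreviate $y=(x,\theta)$.

A \emph{chart} is a triple $(U,a,\iota)$ such that
\begin{itemize}
\item $U$ is a bounded connected open neighborhood of $\Lambda$, invariant under $Z^t$ and $R$;
\item $a:U\to\R$ is smooth, even, and equal to a nonzero constant on $\Lambda_0$, and the field $Y=Z+a\partial_\theta$ is ergodic for $\mu\times d\theta$;
\item $\iota:U\times\T^2\to B$ is a smooth embedding commuting with $R$.
\end{itemize}
Let $J>0$ be the Jacobian of $\iota$. For a field $W$ on $U\times\T^2$ we write $[W]=\iota_*(W/J)$. In other words, $\iota$ carries the vector valued measure $W\,dy\,d\sigma$ to $[W]\vol$. If $W$ is divergence free or reversible, so is $[W]$. The \emph{leaf measure} $\lambda_\sigma$ is the normalized image under $\iota$ of the measure $J\,dy$ on $\Lambda\times\T\times\{\sigma\}$.

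Charts exist. For $U$ take the component of $\{\chi>0\}$ containing $\Lambda$, where $\chi$ is a cutoff. For $a$ take a constant outside a countable set. To get $\iota$, start from the even coordinate $r=x_1+x_2$. For each angle $\vartheta=t,\theta,\sigma$ in turn, make $r$ positive by adding a constant, and replace $(r,\vartheta)$ by the new even coordinate $r\cos2\pi\vartheta$ and the odd coordinate $r\sin2\pi\vartheta$. Keep $x_1-x_2$ as the fourth odd coordinate, and rescale.

A \emph{profile} is a smooth $\beta:\T\to[-1,1]$ which vanishes near $0$, is nonnegative on $[0,1/2]$, and satisfies $\beta(z+1/2)=-\beta(z)$. Its \emph{plateau} is $\Pi=\{|\beta|=1\}$. A \emph{model} is a vector field on $M$ of the form
\begin{equation}\label{model}
V=\alpha+\beta(z)X,\qquad X=[c(\sigma)\chi(x)Y].
\end{equation}
Here $\alpha$ is a constant field on $\T^3$, $\beta$ is a profile, $\chi$ is a cutoff supported in $U$, and $c\ge0$ is smooth, even and vanishes on some interval. The field $X$ is extended to $N$ by zero. We require that
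$$e(V):=\int|\beta|\,dz\int c\,d\sigma>0 .$$
Decompose the volume on $\T^4\times\iota(\Lambda\times\T^2)$ according to $(z,\sigma)$. Since $Z$ is a factor of $Y$, (F2) gives
\begin{equation}\label{entropy}
h_{\vol}(V^1)\ge h_0\,e(V),\qquad h_0=\vol(\Lambda)\,h_\mu(Z^1)>0 .
\end{equation}

\subsection{Drift governed by a winding number}

A \emph{clock} for a chart is a positive function defined near $\Lambda$ of the form $\psi=(ka+Zh)/q$, where $k\in\mathbb N$, $q\in\R\setminus\{0\}$, and $h$ is smooth, odd and $\T$-valued. Clocks are even.

\begin{lemma}\label{Lclock}
Every positive continuous even function $\varphi$ on $\Lambda$ which is constant on $\Lambda_0$ is a uniform limit of clocks.
\end{lemma}

\begin{proof}
Take $b\ne0$ such that $b\varphi-a$ vanishes on $\Lambda_0$. By Theorem D(c), this even function is close to some $Zh_1/k_1$. So it is also close to the even part of $Zh_1/k_1$, which is $Z(h_1-h_1\circ R)/(2k_1)$.
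\end{proof}

The next lemma shows that a drift at the speed of a clock does not use up a dimension.

\begin{lemma}\label{Ldrift}
Let $X=[c\chi Y]$, where $c\ge0$ is smooth and even and $\bar c=\int c>0$. Let $\psi$ be a clock, and let $\chi_1$ be a cutoff supported in $U$ and in the domain of $\psi$. There are nonzero numbers $\delta_m\to0$ such that the fields
$$X_m=[c\chi Y+\delta_m\chi_1\psi\,\partial_\sigma]$$
have the following property. There is a chart $(U',a',\iota')$, depending on $m$, such that $\iota'(\Lambda\times\T^2)=\iota(\Lambda\times\T^2)$ and $X_m=[\bar c\,Y']$ on the image of $\iota'$, the bracket being that of the new chart.

Moreover, if $c>0$ everywhere, then the leaf measures of the new chart converge to the normalized volume on $\iota(\Lambda\times\T^2)$ as $m\to\infty$, uniformly over the leaves.
\end{lemma}

\begin{proof}
Write $q\psi=ka+Zh$. Take $m=1+lk$ with $l\in\mathbb N$, and $\delta=\delta_m=\bar cq/m$. By Theorem D(b), choose $U'$ so small that $\chi=\chi_1=1$ on it. The field $\hat Y=Y/\psi$ on $U'\times\T$ is complete and reversible, preserves $\psi\,dy$, and satisfies $\hat Y(k\theta+h)=q$. Put $C(\sigma)=\bar c^{-1}\int_0^\sigma c$ and
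$$K(y,\sigma)=\big(\hat Y^{-(\bar c/\delta)(C(\sigma)-\sigma)}(y),\,\sigma\big),\qquad
L(x,\theta,\sigma)=\big(x,\ \theta-l\sigma,\ k\theta+h(x)-m\sigma\big).$$
Both maps are diffeomorphisms of $U'\times\T^2$ commuting with $R$. The map $K$ preserves $\psi\,dy\,d\sigma$ and sends $c\hat Y+\delta\partial_\sigma$ to $\bar c\hat Y+\delta\partial_\sigma$. So it sends $(cY+\delta\psi\partial_\sigma)\,dy\,d\sigma$ to $(\bar cY+\delta\psi\partial_\sigma)\,dy\,d\sigma$. The map $L$ preserves the volume, as $m-lk=1$, and
$$L_*\Big(Y+\frac qm\psi\,\partial_\sigma\Big)=Z+a'\partial_\theta=:Y',\qquad a'=\frac{a-lZh}{m}.$$
Take $\iota'=\iota\circ(LK)^{-1}$. The function $a'$ is even and equals $a/m$ on $\Lambda_0$. If $Y'$ had a nonzero invariant function $\varphi(x)e^{2\pi ij\theta}$ with $j\ne0$, then $\varphi^me^{-2\pi ijlh}e^{2\pi ij\theta}$ would be invariant for $Y$. So $Y'$ is ergodic, and we have a chart.

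In the old coordinates, a new leaf is given by $k\theta+h(x)-mC(\sigma)=\sigma'$. The integral of a function $\varphi$ for its leaf measure is proportional to
$$\int_\T\int_\Lambda\frac1k\sum_\theta(\varphi J)(x,\theta,\sigma)\,dx\,d\sigma,$$
where the sum is over the $k$ solutions $\theta$. If $c>0$, then $C$ is a diffeomorphism of $\T$. Approximate $\varphi J$ by trigonometric polynomials in $\theta$. The Riemann--Lebesgue lemma shows that the expression tends to $\int_{\Lambda\times\T^2}\varphi J$, uniformly in $\sigma'$.
\end{proof}

\subsection{Cancellation and spreading}

We have no control of $X_m$ outside the image of $\iota'$. The variable $z$ allows us to remove this part of the field. From now on, a \emph{conjugacy} is a smooth volume-preserving diffeomorphism of $M$.

\begin{lemma}\label{Lcancel}
Let $V=\alpha+\beta(z)X$, where $X$ is any smooth reversible divergence free field supported in a closed cube $Q\subset B$ centered at $0$. Let $\rho:N\to[0,1)$ be smooth and even, with $X\rho=0$. Let $\beta'$ be a profile, $\kappa=\int|\beta|$ and $\ve>0$. Then there are fields
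$$V_n=\alpha_n+\beta'(z)\,\kappa\rho X$$
and conjugacies $H_n$ such that $(H_n)_*V_n\to V$ and the following hold.
\begin{enumerate}
\item[(a)] Let $\Phi:M\to[-1,1]$ be continuous with zero mean. Let $\lambda$ be an $X$-invariant probability measure on $Q$, with $\rho$ constant on its support. Suppose that the integrals of each $\Phi(\xi,z,\cdot)$ for $\lambda$ and for $R_*\lambda$ are within $\ve$ of its integral for $\vol$. Then $|\int\Phi\circ H_n(\xi,z,p)\,d\xi\,d\lambda(p)|<4\ve$ for all $z$ and all large $n$, uniformly in $\lambda$.
\item[(b)] Let $G\subset Q$ be compact and invariant under $X^t$ and $R$. If $\nu$ is a $V_n$-invariant probability measure on $\T^4\times G$, then $(H_n)_*\nu(\T^3\times\Pi\times G)\ge|\Pi|-\ve$, where $\Pi$ is the plateau of $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate $\alpha$ by a sequence of constant fields whose orbits are closed and become equidistributed in $\T^3$. For the $n$th of them, take coordinates $(t_1,t_2,t_3)$, given by a matrix in $SL(3,\Z)$, in which it is $\omega\partial_1$. Put $k(t_3,p)=\beta'(t_3)\rho(p)$ and $l=(1-k)/2$. Choose $r>0$ with $r<l<1-r$ everywhere. Take a smooth $E:\R\to\R$ with $E(t+1)=E(t)+1$ and $E=1$ on $[r,1]$, and put
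$$\gamma(t_2,t_3,p)=\tfrac12\big(E(t_2)+E(t_2-l)\big)\pmod 1 .$$
As $t_2$ runs through $[0,1]$, $\gamma$ rests at $1/2$ for a time $l-r$ and at $1$ for a time $1-l-r$. Its two transitions differ by $1/2$. Since $\beta(z+1/2)=-\beta(z)$,
\begin{equation}\label{mean}
\int_\T\beta(z+\gamma)\,dt_2=k\beta(z).
\end{equation}

By (F3), there is a smooth loop $R_z$, $z\in\T$, of volume-preserving diffeomorphisms of $N$ such that $R_z={\rm id}$ for $z\in[0,1/2]\setminus T_0$ and $R_z|_Q=R|_Q$ for $z\in[1/2,1]\setminus T_0$. Here $T_0$ is a neighborhood of $\{0,1/2\}$ with $|T_0|<\ve$ on which $\beta=0$. For small $\delta,\delta'>0$, with $\omega,\delta,\delta'$ rationally independent, define four conjugacies, each changing one variable:
\begin{align*}
K_1&:z\mapsto z+\gamma, &
K_2&:p\mapsto X^{u}(p),\quad u=\frac1\delta\int_0^{t_2}\big(\beta(z+\gamma)-k\beta(z)\big)\,dt_2,\\
K_3&:p\mapsto R_z(p), &
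K_4&:p\mapsto X^{v}(p),\quad v=\frac k{\delta'}\int_0^z(|\beta|-\kappa)\,dz .
\end{align*}
They are well defined by \eqref{mean} and the choice of $\kappa$. They are volume-preserving diffeomorphisms because $Xu=Xv=0$. With $\alpha'=\omega\partial_1+\delta\partial_2$, we have
\begin{align*}
(K_4)_*(\alpha'+\delta'\partial_z+\kappa kX)&=\alpha'+\delta'\partial_z+k|\beta(z)|X,\\
(K_3)_*(\alpha'+k|\beta(z)|X)&=\alpha'+k\beta(z)X,\\
(K_2)_*(\alpha'+k\beta(z)X)&=\alpha'+\beta(z+\gamma)X,\\
(K_1)_*(\alpha'+\beta(z+\gamma)X)&=\alpha'+\beta(z)X+\delta(\partial_2\gamma)\,\partial_z .
\end{align*}
The map $K_1$ does not depend on $\delta$, and $K_1,K_2,K_3$ do not depend on $\delta'$. Choose first $\delta$ and then $\delta'$ small. Then $K_1K_2K_3K_4$ sends $\alpha'+\delta'\partial_z+\beta'(t_3)\kappa\rho X$ to a field as close as we like to $\omega\partial_1+\beta(z)X$. Let $H_n$ be this map, preceded by the exchange of the coordinates $t_3$ and $z$.

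Consider the measure $d\xi\times\delta_z\times\lambda$ in (a), or an ergodic $\nu$ in (b). After the exchange, $t_3$ and $\rho$ are constant and $(t_1,t_2,z)$ is uniformly distributed. For $z\notin T_0$, the maps $K_4,K_3,K_2$ move $p$ only by the flow of $X$ and by $R$. So they keep the value of $\rho$, preserve $G$, and turn $\lambda$ into $\lambda$ or $R_*\lambda$. On this part of the measure, $K_1$ translates $z$ by a function of $t_2$ alone. This proves (b). It also shows that the integral in (a) is within $3\ve$ of the mean of $\Phi$ over $\{t_3={\rm const}\}$. This mean tends to $0$ uniformly as $n\to\infty$.
\end{proof}

In the next lemma, a \emph{loop in} $O$ is a smooth family $g_t$, $t\in\T$, of volume-preserving diffeomorphisms supported in a compact subset of $O$, with $g_t={\rm id}$ for $t$ near $0$.

\begin{lemma}\label{Lspread}
Let $O$ be as in (F3) and of finite volume, let $K\subset O$ be compact and $\ve>0$.
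\begin{enumerate}
\item[(a)] For any uniformly bounded and uniformly equicontinuous family of functions $\varphi$ on $O$, there is a loop in $O$ such that $\int_\T\varphi(g_ty)\,dt$ is within $\ve$ of the mean of $\varphi$ over $O$, for all $\varphi$ and all $y\in K$.
\item[(b)] There is a loop in $O$ such that $|\{t:g_ty\in K\}|<\vol K/\vol O+\ve$ for all $y\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to find a convex combination of finitely many end points of isotopies as in (F3), since a loop can rest at each of them for nearly the prescribed time.

(a) Let $d=\dim O$ and let $r$ be large. Take a cubic grid of mesh $1/n$ and its translates by the multiples of $(1,\ldots,1)/(nr)$. For each of these $r$ grids, take the closed cells contained in $O$ and shrink them about their centers by the factor $1-1/(2r)$. By (F3), some diffeomorphism permutes the shrunken cells cyclically by translations. If $n$ is large and $y$ is in a shrunken cell, then the average of $\varphi$ along the cycle of $y$ is close to its mean over $O$. Each $y\in K$ is in a shrunken cell for all but at most $d$ of the grids. Now average over the grids.

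(b) Take a continuous $\varphi\ge1_K$ with compact support in $O$ and mean less than $b:=\vol K/\vol O+\ve/3$. Let $\nu$ be a probability measure on the one point compactification of $O$. Applying (a) to a compact set carrying most of $\nu|_O$, we find $g$ with $\nu(\varphi\circ g)<b$. By the Hahn--Banach theorem, some convex combination of the functions $\varphi\circ g$ is less than $b+\ve/3$ everywhere.
\end{proof}

\section{Unique ergodicity}

\begin{proof}[Proof of Theorem B]
After a small perturbation and a linear change of coordinates, the given constant field is tangent to the factor $\T^3$. Taking $c$ small in \eqref{model}, we find a model $V_0$ in the given neighborhood.

Let $\mathcal A$ be the $C^\infty$ closure of the set of fields $H_*V$, where $H$ is a conjugacy and $V$ is a model with $e(V)>e(V_0)/2$. It is a Baire space of divergence free fields. By Pesin's formula \cite{Pesin}, for any smooth divergence free field $W$,
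$$h_{\vol}(W^1)=\inf_n\frac1n\int\log\max_{0\le k\le9}\|\wedge^kDW^n\|\,d\vol .$$
This is upper semicontinuous in $W$. By \eqref{entropy}, it is at least $h_0e(V_0)/2$ on $\mathcal A$.

Let $\Phi:M\to[-1,1]$ be continuous with zero mean, and let $\ve>0$. The set of $W\in\mathcal A$ such that $|\nu(\Phi)|<\ve$ for all $W$-invariant probability measures $\nu$ is open. By Lemma \ref{Lmain} below it is dense. Intersecting over a countable dense set of $\Phi$ and over $\ve=1/n$, we get a dense subset of $\mathcal A$ whose elements have $\vol$ as their only invariant probability measure.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $d=8$ and consider the translation by $\omega$. Apply Theorem B to the constant field $(1,\omega)$. The return map of $W$ to $\{0\}\times\T^8$ is close to the translation and is uniquely ergodic. Its invariant measure is the flux, which has a smooth density close to $1$, and has positive entropy by Abramov's formula. By Moser's theorem, a diffeomorphism close to the identity sends the normalized flux to $\vol$. This gives $f$. For $d>8$, take the product of $f$ with a translation of $\T^{d-8}$. For almost every translation the product is ergodic, hence uniquely ergodic by (F1).
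\end{proof}

\begin{lemma}\label{Lmain}
Let $V$ be a model, let $\Phi:M\to[-1,1]$ be continuous with zero mean, and let $\ve,\zeta\in(0,1/20)$. Every neighborhood of $V$ contains a field $H_*V'$, where $H$ is a conjugacy and $V'$ is a model with $e(V')\ge(1-8\zeta)e(V)$, such that $|\nu(\Phi)|<12\ve$ for all its invariant probability measures $\nu$.
\end{lemma}

\begin{proof}
Put $\eta=\ve\zeta/5$. Fix a profile $\beta'$ whose plateau has measure larger than $1-\min\{\ve,\zeta\}$, to be used in every application of Lemma \ref{Lcancel}. We make a finite number of arbitrarily small perturbations. Whenever a conjugacy $H$ occurs, we pull back $\Phi$ and the neighborhood by $H$ and keep the same notation.

\smallskip
\emph{Step 1. Filling the manifold.} Take a cutoff $\chi'$ supported in $\{\chi=1\}$ such that $\iota((\supp\chi'\setminus\Lambda)\times\T^2)$ has volume less than $\eta/2$. Apply Lemma \ref{Lcancel} with $\rho=(1-\zeta)\chi'$, read in the chart and extended by zero. We get a model with the same chart and with $\chi=\chi'$.

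Let $K=\iota(\supp\chi\times\T\times\supp c)$. The complement of $K$ in the image of $\iota$ corresponds to
$$\big((U\setminus\supp\chi)\times\T^2\big)\cup\big(U\times\T\times(\T\setminus\supp c)\big),$$
which is connected. Hence $B\setminus K$ and $N\setminus K$ are connected. As ${\rm Fix}(R)\cap B$ is a segment, $O=B\setminus(K\cup{\rm Fix}(R))$ is connected too.

Choose finitely many closed balls $B_j\subset O$ such that all the $B_j$ and $RB_j$ are disjoint and cover $O$ up to volume $\eta/4$. The set $O\cap\iota(\Lambda\times\T^2)$ has positive volume. Choose the same number of small balls $B_j'\subset O$, with the same disjointness property, in which this set has density larger than $1-\eta/4$. Apply the disk theorem in the connected oriented manifold $O/R$ and lift the isotopy. We get a diffeomorphism $g$, compactly supported in $O$ and commuting with $R$, which maps each $B_j'$ by a similarity onto $B_j$ or $RB_j$. Replace $\iota$ by $g\circ\iota$. This does not change $X$, and now
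\begin{equation}\label{fill}
\vol\iota(\Lambda\times\T^2)>1-\eta .
\end{equation}

\emph{Step 2. Equidistribution of the leaves.} Add a small positive constant to $c$, and apply Lemma \ref{Ldrift} with any clock and a large $m$. By \eqref{fill}, every new leaf measure integrates each $\Phi(\xi,z,\cdot)$ to within $\ve/4$ of its mean over $N$. Note that $R_*\lambda_\sigma=\lambda_{-\sigma}$. Apply Lemma \ref{Lcancel} with $\ve/4$ and with $\rho=c_2(\sigma)\chi_2(x)$ in the new chart. Here $\chi_2$ is a cutoff, and $c_2:\T\to[0,1)$ is even, vanishes on an interval, and has integral larger than $1-\zeta$. We get a model satisfying \eqref{fill}, $|\Pi|>1-\ve$ and
\begin{equation}\label{leaves}
\Big|\int\Phi(\xi,z,p)\,d\xi\,d\lambda_\sigma(p)\Big|<\ve\qquad\text{for all }z,\sigma\in\T .
\end{equation}

\emph{Step 3. Correcting the atypical orbits.} By Sublemma \ref{SLtest} below, we can pass to a field $\tilde V=\alpha+\beta(z)\tilde X$ and a new chart, with $\tilde X=[\bar cY]$ on the image of $\iota$ and $\vol\iota(\Lambda\times\T^2)>1-2\eta$, such that
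\begin{equation}\label{good}
|\nu(\Phi)|<7\ve\quad\text{for all $\tilde V$-invariant probability measures $\nu$ on }\T^3\times\Pi\times G,
\end{equation}
where $G=\iota(\Lambda\times\T^2)$. By compactness, \eqref{good} still holds for $G=\iota(\supp\chi_3\times\T^2)$ if $\chi_3$ is a cutoff supported close enough to $\Lambda$. We fix this larger $G$.

\smallskip
\emph{Step 4. The remaining orbits.} There is an interval $I_0$ of length $\zeta$ with $\vol\iota(\Lambda\times\T\times I_0)\ge\zeta/2$. Take an even $c_4:\T\to[0,1)$ vanishing near $I_0$, with $\int c_4>1-3\zeta$. Take a cutoff $\chi_4$ supported in the interior of $\{\chi_3=1\}$. Apply Lemma \ref{Lcancel} with $\rho=c_4\chi_4$. The limits of the measures $(H_n)_*\nu$ in part (b) of that lemma are $\tilde V$-invariant and give mass at least $1-2\ve$ to $\T^3\times\Pi\times G$. So, by \eqref{good}, for large $n$ we get a model $V=\alpha+\beta(z)X$ such that
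\begin{equation}\label{good2}
|\nu(\Phi)|<10\ve\quad\text{for all $V$-invariant probability measures $\nu$ on }\T^4\times G .
\end{equation}

The field $X$ vanishes on $O=N\setminus\supp\rho$. This set is connected, as in Step 1, and $\vol O\ge\zeta/2$. The closure $K$ of $N\setminus G$ is contained in $O$, and $\vol K\le2\eta$. By Lemma \ref{Lspread}(b), there is a loop $g_t$ in $O$ with $|\{t:g_tp\in K\}|<\ve$ for all $p\in O$.

Take periodic constant fields $\alpha_n\to\alpha$ and vectors $k_n\in\Z^3\setminus\{0\}$ with $k_n\cdot\alpha_n=0$. The conjugacy $H_n(\xi,z,p)=(\xi,z,g_{k_n\cdot\xi}\,p)$ preserves $\alpha_n+\beta X$. Choose $\alpha_n'$ with $k_n\cdot\alpha_n'\ne0$, so close to $\alpha_n$ that $W_n=(H_n)_*(\alpha_n'+\beta X)\to V$. Along an orbit of $\alpha_n'+\beta X$, either $p$ stays in $N\setminus O\subset G$, where $g_t={\rm id}$, or $p$ is a constant point of $O$. Hence every $W_n$-invariant probability measure gives mass at most $\ve$ to the open set $\T^4\times(N\setminus G)$. So do their limits, which are $V$-invariant. By \eqref{good2}, $W_n$ has the required property for large $n$.

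Steps 1, 2, 3 and 4 multiply $e(V)$ by at least $(1-\zeta)^2$, $(1-\zeta)^2$, $1$ and $(1-\zeta)(1-3\zeta)$ respectively. The product is at least $1-8\zeta$.
\end{proof}

\begin{sublemma}\label{SLtest}
Let $V$ be a model \eqref{model} satisfying \eqref{fill} and \eqref{leaves}. Arbitrarily close to $V$ there is a field $\tilde V=\tilde\alpha+\beta(z)\tilde X$, with $\tilde X$ reversible, divergence free and compactly supported in $B$, which has the following property. For some chart $(U',a',\iota')$ and some constant $\bar c\ge\int c$, we have $\tilde X=[\bar cY']$ on the image of $\iota'$, the set $G=\iota'(\Lambda\times\T^2)$ has volume larger than $1-2\eta$, and \eqref{good} holds.
\end{sublemma}

\begin{proof}
Increase $c$ slightly so that its zero set is $I\cup(-I)$, where $I\subset(0,1/2)$ is a nondegenerate closed interval. Let $J_-$ and $J_+$ be the minimum and the maximum of $J$ on $\Lambda\times\T^2$, and put
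$$\gamma=\ve|I|J_-/J_+ .$$

\emph{Choice of the clock.} If $c(\sigma)>0$, then $\lambda_\sigma$ is ergodic for $X$ by (F2). So $d\xi\times\lambda_\sigma$ is ergodic for both $\alpha+X$ and $\alpha-X$, unless $\alpha$ lies in a countable union of hyperplanes. By Fubini's theorem we can change $\alpha$ slightly so that its coordinates are rationally independent and this ergodicity holds for almost every $\sigma$ with $c(\sigma)>0$. Choose a compact set $T_1$ of such $\sigma$ with $|\{c>0\}\setminus T_1|\le\gamma$. We still write $V$ for the modified model.

Let $\nu$ be a finite $V$-invariant measure on a \emph{fiber} $\T^3\times\{z\}\times\iota(\Lambda\times\T\times\{\sigma\})$, with $z\in\Pi$ and $\sigma\in T_1$. The normalized projection $\pi(\nu)$ of $J^{-1}\nu$ to $\Lambda$ is $Z$-invariant. If $\pi(\nu)=\mu$, then (F1), applied first to $\theta$ and then to $\xi$, shows that $\nu$ is proportional to $d\xi\times\delta_z\times\lambda_\sigma$. Write $\|\nu\|$ for the total mass. By \eqref{leaves} and compactness, there is a weak$^*$ neighborhood $\mathcal U$ of $\mu$ such that, on all these fibers,
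\begin{equation}\label{nbhd}
\pi(\nu)\in\mathcal U\quad\Longrightarrow\quad|\nu(\Phi)|\le2\ve\|\nu\| .
\end{equation}

We may assume that $\mathcal U$ is defined by finitely many inequalities $|\lambda(\varphi_j)-\mu(\varphi_j)|<1$. The continuous function
$$\varphi=\sum_j\Big|\frac1T\int_0^T\varphi_j\circ Z^t\,dt-\mu(\varphi_j)\Big|$$
satisfies $\lambda(\varphi)\ge1$ for each invariant probability measure $\lambda\notin\mathcal U$. For large $T$, the ergodic theorem gives $\mu(\varphi)<\gamma/5$. As $\mu(\Lambda_0)=0$, we can increase $\varphi$ to make it even and constant on $\Lambda_0$, with $\mu(\varphi)<\gamma/2$. By Lemma \ref{Lclock}, there is a clock $\psi$ within $\gamma/2$ of $\varphi+2\gamma$ on $\Lambda$. Then
\begin{equation}\label{psi}
\psi\ge\gamma\ \text{on }\Lambda,\qquad\mu(\psi)\le3\gamma,\qquad\lambda(\psi)\ge1\ \text{ for all invariant }\lambda\notin\mathcal U .
\end{equation}

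\emph{The sector where $X$ vanishes.} Let $\bar\Phi_z(y,\sigma)=\int\Phi(\xi,z,\iota(y,\sigma))\,d\xi$. Take a connected symmetric neighborhood $U_1$ of $\Lambda$, relatively compact in $U$ and in the domain of $\psi$, with $\vol(U_1\setminus\Lambda)$ very small. Lemma \ref{Lspread}(a) applies to $U_1\times\T$ with the measure $\psi\,dy$. Indeed, after extending $\psi|_{U_1}$ to a positive function on $\Sigma$, the substitution $x_1\mapsto\int_0^{x_1}\psi\,dx_1$ turns this measure into the volume. We apply it to the compact set $\Lambda\times\T$, to the functions $(J/\psi)(\cdot,\sigma)$ and $(\bar\Phi_zJ/\psi)(\cdot,\sigma)$ for all $z$ and $\sigma$, and to their compositions with $R$.

Let $g_\sigma$ run through the resulting loop many times at constant speed as $\sigma$ runs through $I$. Put $g_\sigma=Rg_{-\sigma}R$ on $-I$, and $g_\sigma={\rm id}$ elsewhere. The integrals
$$D(y)=\int_{\pm I}\frac J\psi(g_\sigma y,\sigma)\,d\sigma,\qquad
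D_z(y)=\int_{\pm I}\frac{\bar\Phi_zJ}\psi(g_\sigma y,\sigma)\,d\sigma$$
are then as close as we like, uniformly in $y\in\Lambda\times\T$ and $z$, to
$$d=\frac{\int_{\Lambda\times\T\times(\pm I)}J}{\int_{\Lambda\times\T}\psi}\qquad\text{and}\qquad
d_z=\frac{\int_{\Lambda\times\T\times(\pm I)}\bar\Phi_zJ}{\int_{\Lambda\times\T}\psi}.$$
By \eqref{psi} and \eqref{leaves}, $d\ge|I|J_-/(3\gamma)=J_+/(3\ve)$ and $|d_z|\le\ve d$. So we may assume that, for both signs,
\begin{equation}\label{dwell}
D(y)\ge(1-\eta)d\ge J_+/(4\ve),\qquad|D_z(y)|\le2\ve D(y).
\end{equation}

Replace $\iota$ by $\iota_1(y,\sigma)=\iota(g_\sigma y,\sigma)$. This does not change $X=[c\chi Y]$. Since $g_\sigma$ preserves $\psi\,dy$, the new Jacobian $J_1$ satisfies $(J_1/\psi)(y,\sigma)=(J/\psi)(g_\sigma y,\sigma)$. The volume of $\iota_1(\Lambda\times\T\times(\pm I))$ is $\int\psi D\,dy$. By \eqref{fill} and \eqref{dwell}, $G=\iota_1(\Lambda\times\T^2)$ has volume larger than $1-2\eta$.

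Apply Lemma \ref{Ldrift} to this chart and to $\psi$, and put $V_m=\alpha+\beta(z)X_m$. It remains to prove \eqref{good} for $\tilde V=V_m$ with $m$ large.

\smallskip
\emph{The estimate.} Let $\nu_m$ be an ergodic $V_m$-invariant measure on $\T^3\times\Pi\times G$, normalized by $\nu_m(\psi/J_1)=1$. It is carried by one value of $z$. By (F2), the projection of $(\psi/J_1)\nu_m$ to the variables $(y,\sigma)$ is invariant under $cY/\psi+\delta_m\partial_\sigma$. So its $\sigma$-marginal is $d\sigma$. Over each of $I$ and $-I$, it is the product of a probability measure in $y$ with $d\sigma$.

Any limit $\nu$ of the $\nu_m$ has the same properties and is $V$-invariant. Thus $\nu=\int\nu_\sigma\,d\sigma$, where $\nu_\sigma$ is a $V$-invariant measure on the fiber over $\sigma$ with $\nu_\sigma(\psi/J_1)=1$. We distinguish four kinds of $\sigma$.

\begin{enumerate}
\item[(1)] $\sigma\in\pm I$. Here $V=\alpha$, so $\nu$ is invariant under the translations of $\T^3$. By the product structure, the mass of this part and its integral of $\Phi$ are averages of $D$ and of $D_z$ for one and the same probability measure. By \eqref{dwell}, the integral is at most $2\ve$ times the mass in absolute value. Also
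\begin{equation}\label{mass}
\|\nu\|\ge J_+/(2\ve).
\end{equation}
\item[(2)] $\sigma\in T_1$ and $\pi(\nu_\sigma)\in\mathcal U$. Then $|\nu_\sigma(\Phi)|\le2\ve\|\nu_\sigma\|$ by \eqref{nbhd}.
\item[(3)] $\sigma\in T_1$ and $\pi(\nu_\sigma)\notin\mathcal U$. By \eqref{psi}, $1=\nu_\sigma(1/J)\cdot\pi(\nu_\sigma)(\psi)\ge\|\nu_\sigma\|/J_+$. So this part has mass at most $J_+$.
\item[(4)] $c(\sigma)>0$ and $\sigma\notin T_1$. By \eqref{psi}, $\|\nu_\sigma\|\le J_+/\gamma$. These $\sigma$ form a set of measure at most $\gamma$, so this part also has mass at most $J_+$.
\end{enumerate}

With \eqref{mass}, we get $|\nu(\Phi)|\le2\ve\|\nu\|+2J_+\le6\ve\|\nu\|$. This holds for every such limit, so \eqref{good} holds for large $m$.
\end{proof}

\section{Failure of the closing lemma}

\begin{proof}[Proof of Theorem C]
Part (a) follows from unique ergodicity and the variational principle.

By Ruelle's inequality for $f$ and $f^{-1}$, there are positive and negative exponents. If no exponent were zero, then $f$ would have a periodic orbit by \cite{Katok}. This gives (b).

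For (c), take a finite partition $\mathcal P$ into boxes with $h_{\vol}(f,\mathcal P)>0$. Suppose that $\{x_k\}$ has period $r$ and that the lower limit is less than $\ve$ for some $x$. Along a suitable subsequence, the empirical measures of $(f^k(x),k \bmod r)$ converge to an invariant probability measure on $\T^d\times\Z/r\Z$. Its first marginal is $\vol$, and it gives the function $(y,k)\mapsto d(y,x_k)$ an integral less than $\ve$. So $y$ and $x_k$ lie in different elements of $\mathcal P$ with probability at most $\sqrt\ve+\vol\{y:d(y,\partial\mathcal P)\le\sqrt\ve\}$.

By Fano's inequality, the conditional entropy of $\mathcal P$ given $k$ tends to $0$ with $\ve$, uniformly in $r$. The rotation of $\Z/r\Z$ has zero entropy, so this conditional entropy is at least $h_{\vol}(f,\mathcal P)$. This is a contradiction when $\ve$ is small.
\end{proof}

\end{document}
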